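\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{example}[Theorem]{Example}
\newenvironment{Example}{\begin{example}\normalfont}{\end{example}}
\newenvironment{Proof}[1][Proof]{\par\noindent\emph{#1:} }{\hspace*{\fill}$\Box$\par\medskip}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\beff}{\beta_{\mathrm{eff}}}
\newcommand{\Xl}{X_{\mathrm{l}}}
\newcommand{\Xr}{X_{\mathrm{r}}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{\Large\bf Debye screening in the two-dimensional lattice Coulomb gas\\ for all $\beta\le 8\pi$ -- A comparison of Gibbs measures}
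\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The lattice sine-Gordon model is a Bose field with a periodic self-interaction and no bare mass. Integrating out the field turns it into the two-component Coulomb gas. We prove that in two dimensions its correlations decay exponentially, and that its transfer operator has a gap uniform in the volume, for every $\beta\le8\pi$ and every positive activity. More generally, the effective inverse temperature is either zero or at least $8\pi$, and in the first case the gas screens.
\end{abstract}

\section{Introduction}\label{S1}

Whether a massless field acquires a mass through its interaction is a question about the spectrum of a Hamiltonian near its ground state. It is also a question about the decay of correlations in a Gibbs measure. Expansions answer it when the measure is close to one that is explicitly known. They do not apply when the interaction starts out weak, grows with the length scale, and produces a mass only after passing through a range with no small parameter.

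The sine-Gordon field on $\Z^2$ is the standard example. It is equivalent to a gas of charges $\pm1$ with logarithmic interaction, inverse temperature $\beta$ and activity $z/2$. The theory of Kosterlitz and Thouless \cite{KT73,Ko74} predicts that for $\beta<8\pi$ this gas is a screening plasma, however small $z$ may be. Nelson and Kosterlitz \cite{NK77} predicted further that $\beff$, the inverse temperature divided by the dielectric constant, jumps from $8\pi$ to $0$ at the transition.

We prove the first prediction, including the endpoint $\beta=8\pi$, and the inequality contained in the second. For all $\beta$ and $z$, either $\beff\ge8\pi$, or $\beff=0$ and correlations decay exponentially. For $\beta<8\pi$ we also bound the susceptibility as $z\to0$, with an exponent arbitrarily close to the one suggested by scaling. The precise statement is Theorem \ref{main}.

The passage from the field to the gas resembles the method that Betz, Hiroshima, L\H{o}rinczi, Minlos and Spohn \cite{BHLMS} applied to the Nelson model. They write ground state expectations as Gibbs averages, integrate out the Gaussian field, and obtain bounds at any coupling from elementary inequalities. In particular, the variance of their field is the free variance plus the variance of the classical field of the particle. Here the coupling to the charges is imaginary, so that the second term is subtracted. Screening means that it cancels the first term on large scales.

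We prove this cancellation by comparing Gibbs measures, using little more than the Cauchy--Schwarz inequality. A whole block of the gas can be replaced by a single source of unit charges, and this only weakens the screening. It follows that the activity of a block does not tend to zero with its size if $\beff<8\pi$. Joining two such blocks then lowers the variance of the field by a definite amount, unless that variance is already small. After finitely many doublings the blocks form a low temperature system. A percolation argument converts the resulting moment bounds into exponential decay.

Debye screening was established at high temperature by Brydges \cite{Br78} and by Brydges and Federbush \cite{BF80}, and for the planar continuum gas by Yang \cite{Ya87}. Bauerschmidt and Webb \cite{BW24} obtained exponential decay for the continuum model at the free fermion point $\beta=4\pi$. For $4\pi<\beta<8\pi$ a sequence of partially screening phases was proposed in \cite{GN85} and disputed in \cite{FLL95}; our theorem gives full screening in this range on the lattice. From the other side, Fr\"ohlich and Spencer \cite{FS81} proved that screening fails at low temperature. For small activity this was extended to all $\beta>8\pi$ \cite{MK91,DH91}, and Falco \cite{Fa12} constructed the line of critical parameters that ends at $\beta=8\pi$, $z=0$.

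More is known for $z=\infty$, the discrete Gaussian model. Lammers \cite{La22} proved a dichotomy between exponential decay and an effective temperature bounded below by a universal constant. The recent preprint \cite{OAI26} obtains Gaussian scaling limits throughout the rough phase, with the value $8\pi$ at the threshold. Lowering $z$ increases the fluctuations, so these results do not imply screening at finite activity. To our knowledge, screening on the whole interval $\beta<8\pi$ at small activity has remained open.

Our lower bound on the mass is not quantitative, and we do not claim a mass gap for the continuum limit. Nor do we prove that $\beff$ equals $8\pi$ on the critical line.

\section{Representation by a transfer operator}\label{S2}

Fix $\beta,z>0$. For a finite set $\Lambda\subset\Z^2$ let $\av{\cdot}_\Lambda$ be the expectation for the probability measure proportional to
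\begin{equation}\label{SG}
\exp\Big(-\frac1{2\beta}\sum_{xy}(\phi_x-\phi_y)^2+z\sum_{x\in\Lambda}\cos\phi_x\Big)\prod_{x\in\Lambda}d\phi_x .
\end{equation}
The first sum runs over the edges of $\Z^2$, and $\phi=0$ outside $\Lambda$. Distances in $\Z^2$ are measured in the maximum norm.

Regard the second coordinate as time. For $\xi\in\R^N$ put $\xi_0=\xi_{N+1}=0$ and
\[
U(\xi)=\frac1{2\beta}\sum_{j=0}^N(\xi_{j+1}-\xi_j)^2-z\sum_{j=1}^N\cos\xi_j .
\]
The transfer operator $e^{-H_N}$ on $L^2(\R^N)$ has the kernel
\[
\exp\Big(-\frac12U(\xi)-\frac1{2\beta}\sum_{j=1}^N(\xi_j-\xi'_j)^2-\frac12U(\xi')\Big).
\]
It is compact, positive, injective and positivity improving. Hence $H_N$ has a simple lowest eigenvalue $E_N$ with a strictly positive normalized ground state $\Psi_N$. By the spectral theorem, for bounded real $F$ and integer $t\ge0$,
\begin{equation}\label{transfer}
\big(F\Psi_N,e^{-t(H_N-E_N)}F\Psi_N\big)=\lim_{S\to\infty}\av{F(\phi_{\cdot,0})F(\phi_{\cdot,t})}_{[1,N]\times[-S,S]} .
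\end{equation}
Bounds on (\ref{SG}) that are uniform in $\Lambda$ are therefore bounds on the ground state that are uniform in $N$.

\section{Field expectations as Gibbs averages}\label{S3}

Let $G^0$ be the inverse of the Dirichlet Laplacian $-\Delta$ in $\Lambda$, and let $I_n$ be the modified Bessel functions. The Coulomb gas is the probability measure
\[
\cN_\Lambda(\rho)\propto e^{-\frac\beta2(\rho,G^0\rho)}\prod_{x\in\Lambda}I_{\rho_x}(z),\qquad\rho\in\Z^\Lambda .
\]
Inserting $e^{z\cos\phi}=\sum_nI_n(z)e^{in\phi}$ in (\ref{SG}) and doing the Gaussian integral gives, for $a\in\R^\Lambda$,
\begin{align}
\av{e^{(a,\phi)}}_\Lambda&=e^{\frac\beta2(a,G^0a)}\int e^{i\beta(\rho,G^0a)}\,d\cN_\Lambda(\rho),\nonumber\\
\av{(a,\phi)^2}_\Lambda&=\beta(a,G^0a)-\beta^2\int(\rho,G^0a)^2\,d\cN_\Lambda(\rho).\label{dict}
\end{align}
These are the counterparts of the generating function and of the formula for the field fluctuations in \cite{BHLMS}.

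We also need free boundary conditions. A \emph{region} $A$ is a finite union of closed plaquettes $P$ of $\Z^2$ with connected interior, and $\R^A$ is the space of functions on its lattice points. Put
\[
\cD_A(\phi)=\frac12\sum_{P\subset A}\sum_{xy\subset P}(\phi_x-\phi_y)^2,\qquad
W_A(\phi)=\exp\Big(-\frac{\cD_A(\phi)}{2\beta}+\frac z4\sum_{P\subset A}\sum_{x\in P}\cos\phi_x\Big).
\]
If $A$ is tiled by smaller regions, $W_A$ is the product of their weights. If $\Lambda$ lies in the interior of $A$, the restriction of $W_A$ to functions vanishing outside $\Lambda$ is proportional to (\ref{SG}). We write $\av{\cdot}_A$ for the normalized measure $W_A\,d\phi$ on $\R^A$ modulo the shift $\phi\mapsto\phi+2\pi$. The \emph{charge} of a linear functional $\sigma$ on $\R^A$ is $\sigma(1)$.

We extend $\phi$ to each plaquette by bilinear interpolation. Each partial derivative is then a convex combination of two edge differences, so
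\begin{equation}\label{interp}
\int_A|\nabla\phi|^2\le\cD_A(\phi).
\end{equation}
An \emph{$L$-block} is a square region of side $L$, where $L$ is always a power of $2$. For an $L$-block $B$ let $X_0$ be the mean of $\phi$ over $B$, and let $\Xl,\Xr$ be its means over the left and right sides. We add the superscript $B$ when necessary. With $D=\Xr-\Xl=L^{-1}\int_B\partial_1\phi$, define
\[
v_L=\av{D^2}_B,\qquad p_L=\av{\cos\Xr}_B .
\]
The number $p_L$ is the relative weight of total charge one in $B$, compensated on the right side. It plays the role of an activity on scale $L$.

Formula (\ref{dict}) holds in $B$ as well. There $a$ and $\rho$ have total charge zero, $G^0$ is the inverse of $\cD_B$, and the activity is reduced on the boundary. Since $D$ is the $\cD_B$-scalar product of $\phi$ with $x_1/L$, and $\cD_B(x_1/L)=1$, we get
\begin{equation}\label{diel}
v_L=\beta-\frac{\beta^2}{L^2}\int\Big(\sum_xx_1\rho_x\Big)^2d\cN_B(\rho)<\beta .
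\end{equation}
Thus $\beta/v_L$ is the dielectric constant of the block, given by the fluctuations of its dipole moment. Lemma \ref{homog} will show that $v_{2L}\le v_L$, and we define
\[
\beff=\lim_{L\to\infty}v_L\in[0,\beta).
\]

\begin{Theorem}\label{main}
Let $\beta,z>0$.
\begin{itemize}
\item[a)] Either $\beff=0$ or $\beff\ge8\pi$. In particular, $\beff=0$ whenever $\beta\le8\pi$.
\item[b)] If $\beff=0$, there are $C,m>0$ such that for all finite $\Lambda$ and all $x,y$,
\[
0\le\av{\phi_x\phi_y}_\Lambda\le Ce^{-m|x-y|}.
\]
\item[c)] If $\beta<8\pi$ and $\nu>(2-\beta/4\pi)^{-1}$, there is $C=C(\beta,\nu)$ such that $\sum_y\av{\phi_x\phi_y}_\Lambda\le Cz^{-2\nu}$ for all $z\le1$ and all $\Lambda,x$.
\end{itemize}
\end{Theorem}

Part a) is proved in Section \ref{S5}, and parts b) and c) in Section \ref{S6}.

\section{Comparison of Gibbs measures}\label{S4}

A \emph{weight} on a Euclidean space is an even, bounded, continuous function $W\ge0$ with $W(0)>0$. We write $W\succ W'$ if
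\[
(u,v)\mapsto W(u-v)\,W'(u+v)
\]
is a positive semidefinite kernel. This is the positivity behind the inequalities of Ginibre \cite{Gi70} and of Fr\"ohlich and Park \cite{FP78}. The relation is preserved by composition with linear maps. By the Schur product theorem, $W_1\succ W_1'$ and $W_2\succ W_2'$ imply $W_1W_2\succ W_1'W_2'$. Clearly $e^{-q}\succ e^{-q}$ for every nonnegative quadratic form $q$.

Part c) of the next lemma replaces a block by a single source. It is in the spirit of Wells' inequality \cite{BLP81}.

\begin{Lemma}\label{weights}
Let $A$ be a region and $\overline W_A(\phi)=\frac1{2\pi}\int_0^{2\pi}W_A(\phi+\theta)\,d\theta$.
\begin{itemize}
\item[a)] $W_A\succ W_A$ and $W_A\succ e^{-\cD_A/2\beta}$.
\item[b)] $W_A\succ\overline W_A$ and $\overline W_A\succ\overline W_A$.
\item[c)] $W_A\succ1$. If $X$ has charge one and $0<\eps\le\av{\cos X}_A$, then $W_A\succ1+\eps\cos X$.
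\end{itemize}
\end{Lemma}

\begin{Proof}
For $s\ge0$ the kernels $e^{s\cos(u-v)}e^{s\cos(u+v)}=e^{2s\cos u\cos v}$ and $e^{s\cos(u-v)}$ are positive semidefinite. This gives a).

Let $K(u,v)=W_A(u-v)W_A(u+v)$. For each $a\in\R^A$ the kernel
\[
W_A(u-v)\,W_A(u+v+a)=K(u+a/2,v+a/2)
\]
is positive semidefinite, and so is its integral against any positive measure in $a$. Integrating over constant functions $a$ gives $W_A\succ\overline W_A$. Next let $0\le t\le1$ and integrate over $\R^A$ modulo $2\pi$. Since $W_A$ is even,
\[
\int W_A(\phi+a)\,(1+t\cos X(a))\,da=\big(1+t\av{\cos X}_A\cos X(\phi)\big)\int W_A(a)\,da .
\]
This proves c). Finally, $\overline W_A(u-v)\overline W_A(u+v)$ is the mean of $K(u+s,v+t)$ over $s,t\in[0,2\pi]$, which is positive semidefinite.
\end{Proof}

A weight $W$ and a linear subspace $\cH$ define the expectation
\begin{equation}\label{reg}
\av F=\lim_{\kappa\downarrow0}\frac{\int_\cH F\,We^{-\kappa|\phi|^2}d\phi}{\int_\cH We^{-\kappa|\phi|^2}d\phi}.
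\end{equation}
Only two cases will occur. In the first, $W$ has Gaussian decay on $\cH$. In the second, after discarding variables on which neither $W$ nor $F$ depends, $W|_\cH$ is a product over separate copies of regions $A$. Each factor is invariant under the shift by $2\pi$ and bounded by $Ce^{-\cD_A/2\beta}$. For $F$ invariant under these shifts and exponentially bounded, (\ref{reg}) is then the normalized integral over the quotient, by dominated convergence. We call a linear functional \emph{integral}, or \emph{neutral}, if its charge on each of these regions is an integer, or zero. In the first case these words impose no condition. We write $f(\tau)=\av{\cos\tau}$.

\begin{Lemma}\label{compare}
Let $W\succ W'$ and $\cH\subset\cH'$. Let $\av\cdot,f$ belong to $(W,\cH)$ and $\av\cdot',f'$ to $(W',\cH')$. Let $\sigma$ be neutral and $\tau,\tau_1,\tau_2$ integral for both.
\begin{itemize}
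\item[a)] $f(\tau)\ge f'(\tau)$, $\ \av{\sigma^2}\le\av{\sigma^2}'$ and $\av{e^\sigma}\le\av{e^\sigma}'$.
\item[b)] $\big|f(\tau)\av{\sigma\sin\tau}'-f'(\tau)\av{\sigma\sin\tau}\big|^2\le\av{\sigma^2}'-\av{\sigma^2}$.
\item[c)] If $W\succ W$, then $f(\tau)\ge0$, $\ f(\sigma)\ge e^{-\av{\sigma^2}/2}$ and
\begin{equation}\label{RS}
f(\tau_1)^2f(\tau_2)^2\le f(\tau_1+\tau_2)\,f(\tau_1-\tau_2).
\end{equation}
\end{itemize}
\end{Lemma}

For Gaussian measures on lattices, (\ref{RS}) is due to Regev and Stephens-Davidowitz \cite{RS17}.

\medskip
\begin{Proof}
It suffices to work at fixed $\kappa>0$. Let $\phi,\phi'$ be independent samples of the two measures, and put
\[
b(F,G)=\E\big[F(\phi'+\phi)\,\overline{G(\phi'-\phi)}\big].
\]
Substitute $\phi=u-v$ and $\phi'=u+v$. Then $u$ and $v$ range over a common coset $a+\cH$, with $a\in\cH'\cap\cH^\perp$. Their density is proportional to $W(u-v)W'(u+v)e^{-2\kappa|u|^2-2\kappa|v|^2}$. Integrating over $a$ last shows that $b$ is positive semidefinite.

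The inequalities in a) are $b(F,F)\ge0$ for $F=\sin(\tau/2)$, $\sigma$ and $\sinh(\sigma/2)$. Part b) is the Cauchy--Schwarz inequality for $b(\sin\tau,\sigma)$, since $b(\sin\tau,\sin\tau)\le1$.

For c) take the two measures equal, so that $b(e^{i\alpha},e^{i\gamma})=f(\alpha+\gamma)f(\alpha-\gamma)$. The choice $\alpha=\gamma=\tau/2$ gives $f(\tau)\ge0$. Cauchy--Schwarz with $\alpha,\gamma=(\tau_1\pm\tau_2)/2$ gives (\ref{RS}). In particular $f(2\sigma)\ge f(\sigma)^4$, and hence $f(\sigma)\ge f(2^{-k}\sigma)^{4^k}\to e^{-\av{\sigma^2}/2}$.
\end{Proof}

We often use the lemma as follows. Let $A$ be tiled by regions $A_i$. Take $\cH'=\bigoplus_i\R^{A_i}$ and $W=W'=\prod_iW_{A_i}$, and let $\cH$ be the subspace on which the copies of each lattice point agree. Then $\av\cdot=\av\cdot_A$, while under $\av\cdot'$ the pieces are independent. We call this \emph{cutting} $A$. The same can be done with the weights $\overline W_{A_i}$.

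For a vector field $E\in L^2([0,1]^2;\R^2)$ and a block $B=x+[0,L]^2$, put
\[
\sigma_E(\phi)=\int_{[0,1]^2}E(y)\cdot\nabla_y\,\phi(x+Ly)\,dy .
\]
Consider a difference of two means of $\phi$, each over $B$ or over a segment in a fixed position relative to $B$. By the trace and Poincar\'e inequalities it equals $\sigma_E$ for some $E$ that does not depend on $L$.

\begin{Lemma}\label{homog}
We have $\av{e^{\sigma_E}}_B\le e^{\beta\|E\|^2/2}$ and $\av{\sigma_E^2}_B\le\beta\|E\|^2$. If $2^i\le L$ and $E^{(i)}$ is obtained by averaging $E$ over dyadic squares of side $2^{-i}$, then
\begin{equation}\label{hom}
\av{\sigma_E^2}_B^{1/2}\le v_{L/2^i}^{1/2}\,\|E\|+\beta^{1/2}\|E-E^{(i)}\| .
\end{equation}
In particular $v_{2L}\le v_L$.
\end{Lemma}

\begin{Proof}
By (\ref{interp}), $\sigma_E^2\le\|E\|^2\cD_B$. Comparison with the weight $e^{-\cD_B/2\beta}$ gives the first two bounds. Now cut $B$ into $(L/2^i)$-blocks. In each of them $D$ and its vertical analogue have variance $v_{L/2^i}$, and they are uncorrelated by reflection symmetry. Hence $\av{\sigma_{E^{(i)}}^2}_B\le v_{L/2^i}\|E^{(i)}\|^2$, and (\ref{hom}) follows from the triangle inequality. The last claim is the case $E=(1,0)$, $i=1$.
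\end{Proof}

\section{Activity and dielectric constant on large scales}\label{S5}

The constant $8\pi$ enters through the resistance of a square with sparse holes. Let $R\ge4$ and $b$ be integers. Let $S_1,\dots,S_J$ be the unit squares with lower left corner in $R\Z^2\cap[b/4,3b/4)^2$, so that $J\ge(b/4R)^2$ for large $b$. Let $\Omega$ be $[0,b]^2$ with the interiors of the $S_j$ removed. For $u\in H^1(\Omega)$ let $X(u)$ and $X_j(u)$ be the means of $u$ over the right sides of $[0,b]^2$ and of $S_j$. The following estimate is proved in the Appendix.

\begin{Lemma}\label{holes}
For every $\delta>0$ there is $R$ such that, for all large $b$ and all $j$, there is $E_j\in L^2(\Omega;\R^2)$ with
\[
X(u)-X_j(u)=\int_\Omega E_j\cdot\nabla u\quad(u\in H^1(\Omega)),\qquad\|E_j\|^2\le(1+\delta)\frac{\log b}{2\pi}.
\]
\end{Lemma}

\begin{Proposition}\label{activity}
If $\beff<8\pi$, there are $p_*>0$ and powers of two $\ell$ and $b\ge2$ such that
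\begin{equation}\label{pstar}
p_{\ell b^j}\ge p_*\qquad\mbox{for all }j\ge0 .
\end{equation}
In the setting of Theorem \ref{main} c), $b$ and $p_*$ depend only on $\beta$ and $\nu$, and $\ell\le C(\beta,\nu)z^{-\nu}$.
\end{Proposition}

\begin{Proof}
Choose $\bar\beta\in(\beff,8\pi)$ and $0<\gamma<2-\bar\beta/4\pi$. For the second statement take $\bar\beta=\beta$ and $\gamma=1/\nu$. Fix a small $\delta$, then $R$, and then a large power of two $b$, so that Lemma \ref{holes} holds and
\[
\frac J{2e}\,b^{-(1+\delta)\bar\beta/4\pi}\ge b^\gamma .
\]

We first note that $p_L>0$. Expand the numerator of $p_L$ in powers of $z$. All terms are nonnegative by Lemma \ref{compare} c), applied at $z=0$. Keeping the first order term of a corner $x$ of $B$ gives
\begin{equation}\label{pone}
p_L\ge\frac z8\,e^{-zL^2}\av{\cos(\Xr-\phi_x)}_{B,\,z=0}>0 .
\end{equation}
In particular $p_1\ge c(\beta)z$ for $z\le1$.

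Now magnify the geometry of Lemma \ref{holes} by $L$. The $bL$-block $Q$ is tiled by $L$-blocks, and those corresponding to the $S_j$ will serve as sources. Let $W_*$ be the product of $\overline W_B$ over the remaining blocks, and let $\av\cdot_*$ be its expectation. Put $\eps=\min\{p_L,1/J\}$. By Lemma \ref{weights},
\[
W_Q\succ W_*\prod_{j=1}^J(1+\eps\cos X_j),\qquad W_*\succ W_* .
\]
Hence, by Lemma \ref{compare} a) and c),
\[
p_{bL}\ge\frac{\av{\cos X\prod_j(1+\eps\cos X_j)}_*}{\av{\prod_j(1+\eps\cos X_j)}_*}
\ge\frac\eps{2e}\sum_j\av{\cos(X-X_j)}_*
\ge\frac\eps{2e}\sum_je^{-\frac12\av{(X-X_j)^2}_*}.
\]
In the middle step we bounded the denominator by $(1+\eps)^J\le e$, expanded the numerator into cosines, and dropped nonnegative terms.

Cut the perforated square into its $L$-blocks. Neutral functionals have the same law under $\overline W_B$ as under $W_B$. Therefore
\[
\av{(X-X_j)^2}_*\le\sum_B\av{\sigma_{E_j|_B}^2}_B\le\bar\beta\|E_j\|^2\qquad(L\ge L_0).
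\]
If $\bar\beta=\beta$, this holds with $L_0=1$ by Lemma \ref{homog}. In general it holds for some $L_0$ by (\ref{hom}), since only finitely many vector fields are involved and $\bar\beta>\beff$. We conclude that
\[
p_{bL}\ge b^\gamma\min\{p_L,1/J\}\qquad(L\ge L_0).
\]
Thus $p_{L_0b^j}\ge\min\{b^{\gamma j}p_{L_0},1/J\}$. Together with (\ref{pone}) this proves both statements, with $p_*=1/J$.
\end{Proof}

Next we show that a persistent activity drives the dielectric constant to infinity. Suppose that cutting a rectangle hardly changes the variance of the difference between its two ends. Cutting into many pieces then shows that this difference is nearly Gaussian. Cutting into two pieces shows that it is nearly a multiple of $2\pi$. Both can hold only if it is small.

\begin{Proposition}\label{vzero}
Assume (\ref{pstar}). For every $\delta>0$ there is $K=K(\beta,b,p_*,\delta)$ such that $v_L\le\delta$ for all $L\ge K\ell$. In particular $\beff=0$.
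\end{Proposition}

\begin{Proof}
Let $p_L\ge p_*$ and $2^i\le L$, and put $L'=L/2^i$ and $\eta=v_{L'}-v_{2L}$. Let $A$ be the rectangle formed by an $L$-block $B_1$ and its right neighbour $B_2$. Put
\[
\sigma=D^{B_1}+D^{B_2},\qquad\Phi(\lambda)=\av{\cos\lambda\sigma}_A .
\]
Cutting a $2L$-block into two such rectangles, and $A$ into two blocks, gives
\[
2v_{2L}\le\av{\sigma^2}_A\le2v_L\le2\beta .
\]
By Lemma \ref{compare} c), $\Phi\ge e^{-\beta}$ on $[-1,1]$. We use Lemma \ref{compare} b) twice, in the form
\begin{equation}\label{rigid}
\Big|\frac d{d\lambda}\log\frac{f(\tau+\lambda\sigma)}{f'(\tau+\lambda\sigma)}\Big|\le\frac{(\av{\sigma^2}'-\av{\sigma^2})^{1/2}}{f(\tau+\lambda\sigma)\,f'(\tau+\lambda\sigma)} .
\end{equation}

First cut $A$ into its $2\cdot4^i$ blocks $B$ of side $L'$, write $\sigma=2^{-i}\sum_BD^B$, and take $\tau=0$. Then $\av{\sigma^2}'=2v_{L'}$, and $f'(\lambda\sigma)\ge e^{-\beta}$ for $|\lambda|\le1$. The fourth moment of $D$ is bounded in terms of $\beta$ by Lemma \ref{homog}, so
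\[
\log f'(\sigma)=2\cdot4^i\log\av{\cos(2^{-i}D)}_B\le-v_{L'}+C4^{-i}.
\]
Integrating (\ref{rigid}) over $[0,1]$ yields
\begin{equation}\label{gauss}
\log\Phi(1)\le-v_{L'}+C4^{-i}+e^{2\beta}\sqrt{2\eta}.
\end{equation}

Second, cut $A$ into $B_1$ and $B_2$, and take $\tau=\Xr^{B_1}-\Xl^{B_2}$. This functional is integral. It vanishes on the uncut rectangle, so $f(\tau+\lambda\sigma)=\Phi(\lambda)$. By independence and reflection symmetry,
\[
f'(\tau+\lambda\sigma)=h(\lambda)^2,\qquad h(\lambda)=\av{\cos(\Xr+\lambda D)}_{B_1}.
\]
Here $h(0)=p_L$ and also $h(-1)=\av{\cos\Xl}_{B_1}=p_L$. By (\ref{RS}),
\[
h(\lambda)\ge h(\lambda)h(-\lambda)\ge p_L^2\av{\cos\lambda D}_{B_1}^2\ge p_*^2e^{-\beta}\qquad(|\lambda|\le1).
\]
Since $\av{\sigma^2}'-\av{\sigma^2}\le2\eta$ again, integrating (\ref{rigid}) over $[-1,0]$ yields
\begin{equation}\label{lattice}
|\log\Phi(1)|\le e^{3\beta}p_*^{-4}\sqrt{2\eta}.
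\end{equation}

From (\ref{gauss}) and (\ref{lattice}) we obtain, with $C=C(\beta,p_*)$,
\[
v_L\le v_{L'}\le C4^{-i}+C(v_{L/2^i}-v_{2L})^{1/2}.
\]
Fix $i$ with $C4^{-i}\le\delta/2$, and apply this to $L=\ell b^{(i+1)j}$ for $j\ge1$. The ranges $[L/2^i,2L]$ have disjoint interiors. As long as $v_L>\delta$, the decreasing sequence $v$ drops by at least $(\delta/2C)^2$ across each of them. This can happen at most $\beta(2C/\delta)^2$ times.
\end{Proof}

Propositions \ref{activity} and \ref{vzero}, together with (\ref{diel}), prove Theorem \ref{main} a). For the other parts we need a scale on which the field is close to a single multiple of $2\pi$.

\begin{Proposition}\label{locked}
Assume (\ref{pstar}). For every $\delta\in(0,1)$ there are $K'=K'(\beta,b,p_*,\delta)$ and $L\le K'\ell$ such that an $L$-block $B$ satisfies
\begin{equation}\label{good}
\av{1-\cos X_0}_B\le\delta,\qquad\av{(\Xr-X_0)^2}_B\le\delta .
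\end{equation}
\end{Proposition}

\begin{Proof}
Let $Q$ be a $2L$-block, let $B_1,B_2$ be its two lower $L$-blocks, and let $X$ be the mean over their common side. Write $p=p_L$. Lemma \ref{weights} gives $W_Q\succ W_{B_1}\cdot(1+p\cos X)$, and (\ref{RS}) gives $\av{\cos2X}_{B_1}\ge p^4$. Hence
\begin{equation}\label{gain}
\av{\cos X}_Q\ge\frac{p+p(1+p^4)/2}{1+p^2}\ge p+\frac p4(1-p^2)^2 .
\end{equation}
Put $\eta=p_*\delta^2/32$. By Proposition \ref{vzero} and (\ref{hom}), there is $K_1=K_1(\beta,b,p_*,\delta)$ such that for all $L\ge K_1\ell$,
\[
\av{(\Xr^Q-X)^2}_Q\le\eta^2,\qquad\av{(\Xr-X_0)^2}_{B_1}\le\eta^2 .
\]
For such $L$, (\ref{gain}) shows that $p_*\le p_L\le1-\delta/2$ implies $p_{2L}\ge p_L+\eta$. Start from the first scale $\ell b^j\ge K_1\ell$. After at most $1/\eta$ doublings we have $p_L>1-\delta/2$, and then $\av{\cos X_0}_B\ge p_L-\eta\ge1-\delta$.
\end{Proof}

\section{Bounds on ground state expectations}\label{S6}

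Tile the plane by $L$-blocks with corners in $L\Z^2$. Call a finitely supported family of numbers $(g_B)$ \emph{thin} if
\begin{equation}\label{thin}
\sum_{B\subset Q}|g_B|\le t/10\qquad\mbox{for every square $Q$ of $t\times t$ blocks, }t\ge1 .
\end{equation}
A thin external field is too weak to pay for a droplet in which $\phi$ is shifted by $2\pi$. The next result follows from a convergent cluster expansion, which we carry out in the Appendix.

\begin{Proposition}\label{moments}
There are $\delta=\delta(\beta)>0$ and a universal constant $C_0$ such that, if (\ref{good}) holds, then for all finite $\Lambda$ and all real thin $g$,
\[
\Big\langle\exp\sum_Bg_BX_0^B\Big\rangle_\Lambda\le\exp\Big(C_0\sum_Bg_B^2\Big).
\]
\end{Proposition}

For the rest of this section assume $\beff=0$, and fix $L$ as in Proposition \ref{locked} for this $\delta$. Proposition \ref{moments} bounds the covariance as a quadratic form. To get pointwise decay we use the clusters on which $\phi$ has constant sign \cite{ES88}; for height functions see \cite{LO24}.

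Let $r\in[0,\infty)^\Lambda$, extended by zero. Let $\omega$ be a set of edges within $\Lambda$, called open, and let $c(\omega)$ be the number of its clusters in $\Lambda$. For $h\in[0,\infty)^\Lambda$ let $\PP_{\Lambda,h}$ be the probability measure proportional to
\begin{equation}\label{FK}
2^{c(\omega)}\prod_{xy\in\omega}\big(e^{2r_xr_y/\beta}-1\big)\prod_{xy}e^{-(r_x+r_y)^2/2\beta}\prod_{x\in\Lambda}e^{z\cos r_x-h_xr_x}\,dr_x ,
\end{equation}
and write $\PP_\Lambda=\PP_{\Lambda,0}$. Under $\PP_\Lambda$, give the clusters $\cC$ independent fair signs and put $\phi_x=\pm r_x$ accordingly. Summing over $\omega$ shows that $\phi$ has the law (\ref{SG}). Therefore
\begin{equation}\label{ES}
\av{\phi_x\phi_y}_\Lambda=\E_\Lambda[r_xr_y1_{x\leftrightarrow y}],\qquad
\av{e^{(a,\phi)}}_\Lambda=\E_\Lambda\prod_\cC\cosh\Big(\sum_{x\in\cC}a_xr_x\Big).
\end{equation}
We need two properties of these measures.
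\begin{itemize}
\item[(i)] Given that $\cC$ is a cluster, and given $(r,\omega)$ on $\cC$, the rest has the law $\PP_{\Lambda\setminus\cC,h'}$ for some $h'\ge0$.
\item[(ii)] If $\Lambda'\subset\Lambda$ and $h\ge0$, then $\PP_{\Lambda',h}$ is stochastically dominated by $\PP_\Lambda$.
\end{itemize}
Property (i) is read off from (\ref{FK}). For (ii), note that the density of $r$ is a product of single site factors and the Ising partition function with couplings $r_xr_y/\beta$. By Griffiths' inequalities its logarithm has nonnegative mixed second derivatives, so it satisfies the FKG lattice condition. Hence setting $r=0$ on $\Lambda\setminus\Lambda'$ and inserting the factors $e^{-h_xr_x}$ both decrease $r$ stochastically. Given $r$, the law of $\omega$ is a random cluster measure, which increases with the couplings \cite{Gr06}.

Put $V_n(x)=\{y:|y-x|\le n\}$. A cluster \emph{crosses at $x$} if it meets $V_n(x)$ and contains a point at distance $2n$ from $x$. Let $a_n$ be the supremum, over $\Lambda$, $h$ and $x$, of the probability that such a cluster exists. From now on $n$ is a multiple of $8L$.

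\begin{Lemma}\label{cross}
We have $\sum_y\av{\phi_x\phi_y}_\Lambda\le2C_0L^2$, and $a_n\to0$ as $n\to\infty$.
\end{Lemma}

\begin{Proof}
By (\ref{ES}) and (ii), $\av{\phi_x\phi_y}_\Lambda$ is nonnegative and increases to a limit $G(x-y)$ as $\Lambda\uparrow\Z^2$. Apply Proposition \ref{moments} with $g_B=s$ on a square $Q$ of $t\times t$ blocks, and let $s\to0$. This gives
\[
L^{-4}\sum_{x,y\in\mathrm{int}\,Q}G(x-y)\le2C_0t^2 .
\]
Letting $t\to\infty$ we find $\sum_yG(y)\le2C_0L^2$.

By (ii) it suffices to bound $a_n$ for $h=0$. The conditional density of $\phi_y$, given all other variables, is bounded in terms of $\beta$ and $z$. So the probability that some self-avoiding path of $n/4$ sites in $V_{2n}(x)$ has $r\le\eta$ on at least half of its sites is at most
\[
(4n+1)^2\,8^{n/4}(C\eta)^{n/8}.
\]
Fix $\eta>0$ so small that this tends to zero. If there is no such path, apply this to the first and the last $n/4$ sites of an open crossing. We get
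\[
\sum_{y,y'\in V_{2n}(x),\ |y-y'|\ge n/2}r_yr_{y'}1_{y\leftrightarrow y'}\ge(\eta n/8)^2 .
\]
By Markov's inequality this has probability at most $C\eta^{-2}\sum_{|y|\ge n/2}G(y)$, which tends to zero.
\end{Proof}

Call points $x_1,\dots,x_M\in n\Z^2$ \emph{$n$-spread} if their mutual distances are at least $10n$, and every square of side $sn$ with $s\ge1$ contains at most $36s$ of them. A cluster that visits all of them either carries much field, which Proposition \ref{moments} makes unlikely, or can be cut cheaply into many crossing clusters.

\begin{Lemma}\label{many}
For every $\Theta>0$ there is $n$ such that for all $\Lambda$, all $M\ge2$ and all $n$-spread points $x_1,\dots,x_M$,
\[
\PP_\Lambda\big(\mbox{some cluster meets every }V_n(x_i)\big)\le e^{-\Theta M}.
\]
\end{Lemma}

\begin{Proof}
Let $\cC$ be such a cluster, and let $k>0$. Call $i$ \emph{heavy} if $\sum_{x\in\cC\cap V_{4n}(x_i)}r_x>kn$, and \emph{light} otherwise.

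Suppose first that at least $M/2$ indices are heavy. With $c=10^{-6}$, put $g_B=cL/n$ for the blocks in the squares $x_i+[-5n,5n]^2$, and $g_B=0$ otherwise. This family is thin. Indeed, if $tL\le n$, the sum in (\ref{thin}) is at most $ct$. If $tL>n$, then $Q$ meets at most $36\cdot11\,tL/n$ of the squares, and each contributes at most $100cn/L$. Moreover $\sum_Bg_B^2=100c^2M$. Write $\sum_Bg_BX_0^B=(a,\phi)$; then $a\ge0$, and $a=c/(Ln)$ on each $V_{4n}(x_i)$. By (\ref{ES}) and Proposition \ref{moments}, the present case has probability at most
\[
2\exp\Big(100c^2C_0M-\frac{ckM}{2L}\Big).
\]
We fix $k$, independently of $n$, so that this is at most $\frac12e^{-\Theta M}$.

Otherwise there is a set $I$ of $\lceil M/2\rceil$ light indices. Fix $I$, and let $i\in I$. Among the $n$ disjoint pairs of layers $\{x:|x-x_i|\in\{t,t+1\}\}$, with $t=2n,2n+2,\dots,4n-2$, there is one in which the sum of $r$ over $\cC$ is at most $k$. Fix such a $t$. Since $M\ge2$, the cluster $\cC$ leaves $V_{4n}(x_i)$. So the restriction of $\omega$ to $V_t(x_i)$ has a component $\cC_i\subset\cC$ that meets $V_n(x_i)$ and reaches distance $t$ from $x_i$. Let
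\[
F_i=\{xy:\ x\in\cC_i,\ |y-x_i|=t+1,\ r_y\le k\}.
\]
The number $t$ is the largest distance of a point of $\cC_i$ from $x_i$. Hence $F_i$ is determined by $\cC_i$ and $r$. It contains all open edges that leave $\cC_i$, and $\sum_{xy\in F_i}r_xr_y\le2k^2$.

Close the edges of $\bigcup_{i\in I}F_i$ and call the result $\omega'$. In $\omega'$ each $\cC_i$ is a cluster that lies in $V_{4n}(x_i)$ and crosses at $x_i$. Let $N_i$ denote the number of clusters with these two properties. We have $c(\omega)\le c(\omega')$. So by (\ref{FK}), the configurations $\omega$ that lead to given $r$, $\omega'$ and $(\cC_i)_{i\in I}$ have total weight at most
\[
\prod_{i\in I}\prod_{xy\in F_i}e^{2r_xr_y/\beta}\le e^{4k^2|I|/\beta}
\]
times that of $\omega'$. The probability of this case, for the given $I$, is therefore at most $e^{4k^2|I|/\beta}\,\E_\Lambda\prod_{i\in I}N_i$.

Reveal the clusters that meet $V_n(x_i)$ one at a time. By (i), $\PP_{\Lambda,h}(N_i\ge j)\le a_n^j$, so $\E_{\Lambda,h}N_i\le a_n/(1-a_n)$ for all $\Lambda$ and $h$. Clusters counted by different $N_i$ are distinct. Summing over them one after another and using (i) again gives $\E_\Lambda\prod_{i\in I}N_i\le(a_n/(1-a_n))^{|I|}$. The second case thus has total probability at most
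\[
2^M\Big(\frac{e^{4k^2/\beta}a_n}{1-a_n}\Big)^{\lceil M/2\rceil}.
\]
By Lemma \ref{cross} this is at most $\frac12e^{-\Theta M}$ for large $n$.
\end{Proof}

It remains to find spread points on a long path without paying too much entropy. A \emph{box of level $j$} is a square of $2^j\times2^j$ sites of $\Z^2$. A path \emph{spans} a box if it lies in the box and touches two opposite sides. The next lemma, proved in the Appendix, is a variant of the binary tree embeddings used in percolation theory; see \cite{Ra15}.

\begin{Lemma}\label{tree}
For each box $Q$ of level $j$ there is a family $\cT(Q)$ of at most $256^{2^j}$ sets such that every path spanning $Q$ contains one of them. Each $T\in\cT(Q)$ has $2^j$ points, and at most $36s$ of them lie in any square of side $s\ge1$.
\end{Lemma}

\begin{Proof}[Proof of Theorem \ref{main} b) and c)]
In the setting of c), Propositions \ref{activity} and \ref{locked} give $L\le C(\beta,\nu)z^{-\nu}$. So c) follows from Lemma \ref{cross}.

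For b), take $n$ from Lemma \ref{many} with $\Theta=1000$. Suppose that $x\leftrightarrow y$ and $|x-y|\ge2^jn$, with $j\ge8$. An open path from $x$ to $y$ visits tiles $nw+[0,n)^2$ whose labels $w$ form a path in $\Z^2$. An initial part of this path spans one of the $4^j$ boxes $Q$ of level $j$ that contain its first point. It therefore contains some $T\in\cT(Q)$. For each $T$ fix a largest residue class $T'\subset T$ modulo $10\Z^2$. Then $nT'$ is $n$-spread and has at least $2^j/100$ points. By Lemma \ref{many},
\[
\PP_\Lambda(x\leftrightarrow y)\le4^j\,256^{2^j}e^{-10\cdot2^j}\le e^{-2^j}.
\]
Proposition \ref{moments} for a single block, together with (\ref{ES}), shows that $\E_\Lambda r_x^4$ is bounded uniformly in $x$ and $\Lambda$. The claim now follows from the first identity in (\ref{ES}) and H\"older's inequality.
\end{Proof}

We close with some consequences, valid whenever $\beff<8\pi$, and hence for all $\beta\le8\pi$ and $z>0$. The measure (\ref{SG}) satisfies the FKG inequality. For a real Lipschitz function $F$, the functions $\sum_x\|\partial_xF\|_\infty\phi_x\pm F$ are increasing. As observed by Newman \cite{Ne80}, this bounds all covariances by the two-point function. In our case,
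\begin{equation}\label{newman}
|\av{F_1F_2}_\Lambda-\av{F_1}_\Lambda\av{F_2}_\Lambda|\le C\sum_{x,y}\|\partial_xF_1\|_\infty\|\partial_yF_2\|_\infty\,e^{-m|x-y|}.
\end{equation}

\begin{Example}{\bf Spectral gap}\\
Let $F$ be a bounded Lipschitz function on $\R^N$. By (\ref{transfer}) and (\ref{newman}), the spectral measure of $H_N$ in the vector $F\Psi_N$ gives no weight to $(E_N,E_N+m)$. These vectors span a dense subspace. Hence $H_N$ has a gap of size at least $m$ above its ground state, for every $N$.
\end{Example}

\begin{Example}{\bf Charge correlations}\\
Since $\sum_nnI_n(z)e^{in\phi}=iz\sin\phi\,e^{z\cos\phi}$, we have for $x\ne y$
\[
\Big|\int\rho_x\rho_y\,d\cN_\Lambda\Big|=z^2|\av{\sin\phi_x\sin\phi_y}_\Lambda|\le Cz^2e^{-m|x-y|}.
\]
The correlation functions of the individual particles are $(z/2)^k\av{\prod_{j=1}^ke^{\pm i\phi_{x_j}}}_\Lambda$. By (\ref{newman}) they all cluster exponentially. This is Debye screening in the sense in which it was proved at high temperature in \cite{Br78,BF80,Ya87}.
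\end{Example}

\begin{Example}{\bf External charges}\\
For real $q$, the free energy of an external charge $q$ at $x$ is $-\beta^{-1}\log\av{e^{iq\phi_x}}_\Lambda$. By Lemma \ref{compare} c) it is at most $Cq^2/2\beta$, uniformly in $\Lambda$. By (\ref{newman}), the effective interaction of two external charges then decays exponentially with their distance. This includes fractional charges, which are not screened in the Kosterlitz--Thouless phase \cite{FS81,MK91}.
\end{Example}

\section{Appendix}

\subsection{Proof of Lemma \ref{holes}}

Constants $C$ in this proof are universal. Let $S_j'$ be the square of side $3$ concentric with $S_j$; these squares are disjoint. By the Sobolev extension theorem and Poincar\'e's inequality, $u\in H^1(\Omega)$ extends to $[0,b]^2$ with
\[
\|\nabla u\|_{L^2(S_j)}\le C\|\nabla u\|_{L^2(S_j'\setminus S_j)} .
\]
Thus $\|\nabla u\|_{L^2(S)}\le C\|\nabla u\|_{L^2(\Omega)}$, where $S=\bigcup_jS_j$.

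Let $y_j$ be the centre of $S_j$, and let $M(t)$ be the mean of $u$ over the Euclidean circle of radius $t$ about $y_j$. The trace and Poincar\'e inequalities, together with the scale invariance of the Dirichlet integral, give
\[
|X_j(u)-M(1)|+|X(u)-M(b/8)|\le C\|\nabla u\|_{L^2(\Omega)} .
\]
Furthermore $M(b/8)-M(1)=\int E\cdot\nabla u$, where $E$ is the radial field of size $1/(2\pi t)$ at distance $t\in[1,b/8]$ from $y_j$, and zero elsewhere. We have
\[
\|E\|^2_{L^2(\Omega)}\le\frac{\log b}{2\pi},\qquad
\|E\|^2_{L^2(S)}\le C\sum_{w\in\Z^2,\ 0<|w|\le b}(R|w|)^{-2}\le\frac{C\log b}{R^2}.
\]
Splitting the integral into its parts over $\Omega$ and $S$, we find
\[
|X(u)-X_j(u)|\le\Big(\big(1+C/R\big)\sqrt{\tfrac{\log b}{2\pi}}+C\Big)\|\nabla u\|_{L^2(\Omega)} .
\]
Take first $R$ and then $b$ large, and apply the Riesz representation theorem.\hfill$\Box$

\subsection{Proof of Proposition \ref{moments}}

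Let $Q$ be a square of $L$-blocks that contains the support of $g$ and has $\Lambda$ in its interior. Put $\cH'=\bigoplus_{B\subset Q}\R^B$. For a side $e$ of one of these blocks, let $\nabla_eX$ be the difference of the means over $e$ computed in the two bordering blocks. A block outside $Q$ contributes zero. For $K\ge1$ consider the weight
\[
W=\prod_BW_B\prod_ee^{-K(\nabla_eX)^2}.
\]
It satisfies $W\succ W$ and has Gaussian decay on $\cH'$. Let $\cH$ be the subspace on which the copies of each lattice point agree and vanish outside $\Lambda$. On $\cH$ the weight is proportional to (\ref{SG}). By Lemma \ref{compare} a) it suffices to prove the bound for $(W,\cH')$.

Write the field in $B$ as $2\pi n_B+Y_B$, with $n_B\in\Z$ and $y_B:=X_0(Y_B)\in[-\pi,\pi)$. Put $n_B=0$ outside $Q$. The expectation in question equals $\Xi(g)/\Xi(0)$, where
\[
\Xi(g)=\sum_n\E\Big[\prod_Be^{g_B(2\pi n_B+y_B)}\prod_ee^{-K(2\pi\nabla_en+\eta_e)^2}\Big],\qquad\eta_e=\nabla_eX(Y).
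\]
Under $\E$ the $Y_B$ are independent, with the symmetric laws $\av\cdot_B$. We now allow complex thin $g$, so that $|g_B|\le1/10$. The function $\mu(t)=\E e^{ty_B}$ satisfies $|e^{ty_B}/\mu(t)|\le2$ for $|t|\le1/10$, and $\mu(t)\le e^{\pi^2t^2/2}$ for real $t$.

Write $e^{-K(2\pi k+\eta)^2}=1_{k=0}+u(k,\eta)$ and expand the product over $e$. Call two sides adjacent if they share an endpoint or border a common block. A \emph{polymer} is a connected set of sides. In each term of the expansion, the sides that carry a factor $u$ split into mutually non-adjacent polymers $S_i$, and $\nabla n$ vanishes on all other sides.

The four sides at a corner of the tiling meet at most one $S_i$. So the restriction of $\nabla n$ to $S_i$ has no circulation, and it is the gradient of a unique finitely supported integer function $n^{(i)}$. This function vanishes outside the bounding rectangle of $S_i$. We have $n=\sum_in^{(i)}$, and the $n^{(i)}$ can be chosen independently. Different polymers involve different variables $Y_B$. Therefore
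\[
\Xi(g)=\prod_B\mu(g_B)\sum_{\{S_i\}}\prod_i\zeta_g(S_i),
\]
where the sum is over families of disjoint, non-adjacent polymers, and
\[
\zeta_g(S)=\sum_{n:\ \nabla n=0\ \mathrm{off}\ S}e^{2\pi\sum_Bg_Bn_B}\;
\E\Big[\prod_{B\ \mathrm{borders}\ S}\frac{e^{g_By_B}}{\mu(g_B)}\prod_{e\in S}u(\nabla_en,\eta_e)\Big].
\]
The symmetry $(n,Y)\mapsto(-n,-Y)$ shows that $\zeta_{-g}=\zeta_g$.

We next bound these activities. A finite connected set of blocks lies in a square whose side is at most half its perimeter. Applying (\ref{thin}) to the components of the level sets of $n$ gives
\[
2\pi\sum_B|g_Bn_B|\le\sum_e|\nabla_en| .
\]
Put $\bar u(\eta)=\sum_{k\in\Z}e^{|k|}|u(k,\eta)|$. The sides can be divided into four classes so that no two sides of a class border a common block. Within a class the $\eta_e$ are independent, and H\"older's inequality gives
\[
|\zeta_g(S)|\le4^{|S|}\,\E\prod_{e\in S}\bar u(\eta_e)\le\Big(4\max_e\|\bar u(\eta_e)\|_4\Big)^{|S|}.
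\]
The function $\bar u$ is continuous and satisfies $\bar u(\eta)\le Ce^{|\eta|}$, and $\bar u(0)\to0$ as $K\to\infty$. By (\ref{good}) and lattice symmetry, $\E\eta_e^2\le C\delta$. By Lemma \ref{homog}, $\E e^{8|\eta_e|}\le C(\beta)$. Hence, for any $\eps_0>0$, we can choose first $K$ and then $\delta=\delta(\beta)$ so that
\begin{equation}\label{small}
|\zeta_g(S)|\le\eps_0^{|S|}\qquad\mbox{for all polymers $S$ and all complex thin }g .
\end{equation}

We use the convergence theorem for polymer expansions \cite{KP86}, \cite[Chapter 5]{FV17}, in the following form. There is a universal $\eps_0>0$ such that (\ref{small}) implies
\[
\sum_{\{S_i\}}\prod_i\zeta_g(S_i)=\exp\sum_\Gamma\Phi_g(\Gamma),\qquad\Phi_g(\Gamma)=a(\Gamma)\prod_{S\in\Gamma}\zeta_g(S).
\]
Here $\Gamma$ runs over finite collections of polymers, with repetitions, whose union is connected. The coefficients $a(\Gamma)$ do not depend on $g$. With $\|\Gamma\|=\sum_{S\in\Gamma}|S|$, they satisfy
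\begin{equation}\label{KP}
\sum_{\Gamma\ni e}|a(\Gamma)|\,(2\eps_0)^{\|\Gamma\|}\le1\qquad\mbox{for every side }e .
\end{equation}

The term $\Phi_g(\Gamma)$ depends only on the values of $g$ in a square $Q_\Gamma$ around $\Gamma$, with a side of at most $4\|\Gamma\|$ blocks. Put $s=10\sum_{B\subset Q_\Gamma}|g_B|$. The function $t\mapsto\Phi_{tg}(\Gamma)$ is even and analytic. It is bounded by $|a(\Gamma)|\eps_0^{\|\Gamma\|}$ for $|t|\le\max\{1,1/s\}$, because the restriction of $tg$ to $Q_\Gamma$ is then thin. The Schwarz lemma gives
\[
|\Phi_g(\Gamma)-\Phi_0(\Gamma)|\le2|a(\Gamma)|\eps_0^{\|\Gamma\|}s^2\le C|a(\Gamma)|\eps_0^{\|\Gamma\|}\|\Gamma\|^2\sum_{B\subset Q_\Gamma}|g_B|^2 .
\]
If $B\subset Q_\Gamma$ and $\|\Gamma\|=k$, then $\Gamma$ contains one of $Ck^2$ sides near $B$. By (\ref{KP}), the sum of the right hand side over $\Gamma$ is at most $C\sum_kk^42^{-k}\sum_B|g_B|^2$. Together with the bound on $\mu$, this proves the proposition.\hfill$\Box$

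\subsection{Proof of Lemma \ref{tree}}

For a box $Q$ of level $0$ put $\cT(Q)=\{Q\}$. For level $j\ge1$, let $\cT(Q)$ consist of all unions $T_1\cup T_2$ with $T_i\in\cT(Q_i)$, where $Q_1,Q_2\subset Q$ are disjoint boxes of level $j-1$. Each member has $2^j$ points. The number $t_j$ of members satisfies $t_j\le(4^jt_{j-1})^2$, and so
\[
2^{-j}\log t_j\le\sum_{i\ge1}2^{1-i}\,i\log4=\log256 .
\]

For $i\le j$, a set $T\in\cT(Q)$ is covered by disjoint boxes of level $i$, each holding $2^i$ of its points. At most nine of them meet a given box of level $i$. Hence any box of level $i$ contains at most $9\cdot2^i$ points of $T$, and this is trivially true for $i>j$ as well. The sites in a square of side $s\ge1$ lie in a box with $2^i\le4s$. This gives the bound $36s$.

Finally, let a path span $Q$, say from left to right. In each of the left and right halves of $Q$ it has a subpath that stays in that half and joins its two extreme columns. Stop this subpath as soon as it has visited $2^{j-1}$ columns or $2^{j-1}$ rows. It then spans a box of level $j-1$ contained in that half. By induction, the path contains a member of $\cT(Q)$.\hfill$\Box$

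\begin{thebibliography}{99}
\small
\bibitem{BW24} R. Bauerschmidt, C. Webb, The Coleman correspondence at the free fermion point, J. Eur. Math. Soc. 26 (2024).
\bibitem{BHLMS} V. Betz, F. Hiroshima, J. L\H{o}rinczi, R. A. Minlos, H. Spohn, Ground state properties of the Nelson Hamiltonian -- A Gibbs measure-based approach, Rev. Math. Phys. 14 (2002).
\bibitem{BLP81} J. Bricmont, J. L. Lebowitz, C.-E. Pfister, Periodic Gibbs states of ferromagnetic spin systems, J. Stat. Phys. 24 (1981).
\bibitem{Br78} D. Brydges, A rigorous approach to Debye screening in dilute classical Coulomb systems, Commun. Math. Phys. 58 (1978).
\bibitem{BF80} D. Brydges, P. Federbush, Debye screening, Commun. Math. Phys. 73 (1980).
\bibitem{DH91} J. Dimock, T. R. Hurd, A renormalization group analysis of the Kosterlitz--Thouless phase, Commun. Math. Phys. 137 (1991).
\bibitem{ES88} R. G. Edwards, A. D. Sokal, Generalization of the Fortuin--Kasteleyn--Swendsen--Wang representation and Monte Carlo algorithm, Phys. Rev. D 38 (1988).
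\bibitem{Fa12} P. Falco, Kosterlitz--Thouless transition line for the two dimensional Coulomb gas, Commun. Math. Phys. 312 (2012).
\bibitem{FLL95} M. E. Fisher, X.-J. Li, Y. Levin, On the absence of intermediate phases in the two-dimensional Coulomb gas, J. Stat. Phys. 79 (1995).
\bibitem{FV17} S. Friedli, Y. Velenik, \emph{Statistical Mechanics of Lattice Systems}, Cambridge University Press, 2017.
\bibitem{FP78} J. Fr\"ohlich, Y. M. Park, Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems, Commun. Math. Phys. 59 (1978).
\bibitem{FS81} J. Fr\"ohlich, T. Spencer, The Kosterlitz--Thouless transition in two-dimensional Abelian spin systems and the Coulomb gas, Commun. Math. Phys. 81 (1981).
\bibitem{GN85} G. Gallavotti, F. Nicol\`o, The ``screening phase transitions'' in the two-dimensional Coulomb gas, J. Stat. Phys. 39 (1985).
\bibitem{Gi70} J. Ginibre, General formulation of Griffiths' inequalities, Commun. Math. Phys. 16 (1970).
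\bibitem{Gr06} G. Grimmett, \emph{The Random-Cluster Model}, Springer, 2006.
\bibitem{Ko74} J. M. Kosterlitz, The critical properties of the two-dimensional xy model, J. Phys. C 7 (1974).
\bibitem{KT73} J. M. Kosterlitz, D. J. Thouless, Ordering, metastability and phase transitions in two-dimensional systems, J. Phys. C 6 (1973).
\bibitem{KP86} R. Koteck\'y, D. Preiss, Cluster expansion for abstract polymer models, Commun. Math. Phys. 103 (1986).
\bibitem{La22} P. Lammers, A dichotomy theory for height functions, arXiv:2211.14365.
\bibitem{LO24} P. Lammers, S. Ott, Delocalisation and absolute-value-FKG in the solid-on-solid model, Probab. Theory Relat. Fields 188 (2024).
\bibitem{MK91} D. H. U. Marchetti, A. Klein, Power-law falloff in two-dimensional Coulomb gases at inverse temperature $\beta>8\pi$, J. Stat. Phys. 64 (1991).
\bibitem{NK77} D. R. Nelson, J. M. Kosterlitz, Universal jump in the superfluid density of two-dimensional superfluids, Phys. Rev. Lett. 39 (1977).
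\bibitem{Ne80} C. M. Newman, Normal fluctuations and the FKG inequalities, Commun. Math. Phys. 74 (1980).
\bibitem{OAI26} OpenAI, BKT universality for height and planar spin fields, preprint, September 2026, github.com/openai/math.
\bibitem{Ra15} B. R\'ath, A short proof of the phase transition for the vacant set of random interlacements, Electron. Commun. Probab. 20 (2015).
\bibitem{RS17} O. Regev, N. Stephens-Davidowitz, An inequality for Gaussians on lattices, SIAM J. Discrete Math. 31 (2017).
\bibitem{Ya87} W.-S. Yang, Debye screening for two-dimensional Coulomb systems at high temperatures, J. Stat. Phys. 49 (1987).
\end{thebibliography}

\end{document}
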